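\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\td}{td}

\title[Iitaka's conjecture via Bergman kernels]{Iitaka's uniformisation conjecture\\
via Bergman kernels and approximate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q30, 32J27, 32A25}
\keywords{universal cover, Bergman kernel, approximate group}

\begin{document}

\begin{abstract}
H\"oring, Peternell and Radloff showed, in four separate cases, that a compact
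K\"ahler fourfold covered by $\C^4$ is a finite \'etale quotient of a torus.
We give one short proof, which needs no case distinction and works in every
dimension. It rests on a counting argument for Bergman kernels on the
universal cover and makes no use of minimal models.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns Iitaka's conjecture on the compact quotients of affine space.

\begin{conjecture}[$I_n$]
A compact K\"ahler manifold with universal cover $\C^n$ has a finite \'etale
cover which is a torus.
\end{conjecture}

For $n\le 3$ this is due to Nakayama \cite{Nak99a,Nak99b}, see also
\cite{CZ05}. In dimension four, H\"oring, Peternell and Radloff obtained the
following result.

\begin{theorem}[{\cite[Thm.~1.2]{HPR11}}]\label{thm:hpr}
A compact K\"ahler fourfold $X$ with universal cover $\C^4$ has a finite \'etale
cover which is a torus in each of these cases:
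\begin{enumerate}
\item $X$ is projective and $\kappa(X)\ge0$;
\item $X$ is non-projective and is covered by compact subvarieties of positive
dimension;
\item $X$ contains neither surfaces nor divisors;
\item $K_X^2=0$ and $\kappa(X)\ge0$.
\end{enumerate}
\end{theorem}

They treat each case by a different method. The first uses the minimal model
program, non-vanishing for threefolds and the extension theorem of Demailly,
Hacon and P\u aun. The second is an induction over fibre spaces. The third uses
theorems of Brunella, Bando--Siu and Mok, and the fourth uses deformation theory
in the style of Miyaoka. Our argument needs none of the four hypotheses, so we
obtain Theorem~\ref{thm:hpr} as a special case of

\begin{theorem}\label{thm:main}
Conjecture $I_n$ holds for every $n$.
\end{theorem}

The statement of Theorem~\ref{thm:main} is not new. Campana observed that it
follows from his abelianity conjecture, and a proof of that conjecture is given
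in the recent preprint \cite{OAI26}. That proof, of a much more general theorem,
goes through a zero-in-the-spectrum theorem for orbifold covers, a minimal
fibration built from cycle spaces, a discreteness theorem for monodromy, a
compactification of leaves, positivity of orbifold cotangent bundles and a
descent theorem for orbifolds over tori. We need none of these steps.

Here is the idea. Write $X=\C^n/\Gamma$ and let $\omega$ be a K\"ahler form.
For a suitable integer $a$ and all $t>0$, the Bergman kernel of the real class
$aK_X+t\omega$ defines an invariant pseudodistance $\delta_t$ on $\C^n$. The
total mass $d_t$ of the kernel is a polynomial in $a$ and $t$. Taking powers of
the kernel, we deduce that a $\delta_t$-ball of any fixed radius less than
$\pi/2$ contains about $1/d_t$ points of the orbit of its centre
(Proposition~\ref{prop:count}). This is the main new point. It produces subsets
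of $\Gamma$ with bounded doubling, hence, as $t\to0$, a nilpotent subgroup.
Using this subgroup and Stokes' theorem we show that the Albanese fibres of a
finite cover of $X$ are of general type. From there the conclusion is classical.

Besides standard tools, we quote the $L^2$-index theorem, the theorem of
Breuillard, Green and Tao on sets of small doubling, the Kobayashi--Ochiai
theorem, Campana's results on special manifolds, and $C_{n,m}$ over tori with
Kawamata's theorem on the Albanese map. They are stated below as
Theorems~\ref{thm:special}, \ref{thm:wang}, \ref{thm:index} and~\ref{thm:bgt}.
The geometric ones are also used in \cite{OAI26}. They leave open the essential
case, in which $\Gamma$ has no infinite linear quotient.

Several ideas are borrowed. Twisting by a line bundle of small curvature
$t\omega$ on the universal cover is Gromov's device \cite{Gro91}.
Lemma~\ref{lem:positive} is an analytic relative of results in
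\cite{Tak99,DD14}. Forms with values in a Hilbert space are used in
\cite{Mok00} and \cite{OAI26}, and the latter also proceeds by proving
positivity along the Albanese fibres of a cover of maximal irregularity.
Section~\ref{sec:nil} is modelled on the nilpotent groups arising in collapse
with a lower Ricci bound \cite{KW11,BGT12,Zam21}. Section~\ref{sec:red} adapts
Kawamata's study of finite covers of tori \cite{Kaw81}; a related statement is
in \cite{CCE15}.

\medskip
\begin{center}{\bf Notation}\end{center}

Throughout, $X=\C^n/\Gamma$ is a compact K\"ahler manifold with $n\ge1$ and
$\Gamma=\pi_1(X)$. Since $\C^n$ is contractible, $\Gamma$ has cohomological
dimension $2n$; in particular it is torsion-free. We identify forms and measures
on $X$ with invariant ones on $\C^n$. We put
$dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $K=c_1(K_X)$, and write $d\lambda$
for Lebesgue measure. We fix a K\"ahler form $\omega$ and smooth real functions
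$\varphi,\psi$ on $\C^n$ with
\[
dd^c\varphi=\omega,\qquad \omega^n=e^{\psi}d\lambda .
\]
Thus $dd^c\psi$ represents $K$. A fibration is a surjective holomorphic map with
connected fibres. A point counts as a manifold of general type.

\section{A reduction to the Albanese fibres}\label{sec:red}

We recall two results and use them to settle the case where the Albanese fibres
are of general type.

\begin{theorem}\label{thm:special}
Let $M$ be a compact complex manifold admitting a holomorphic map $\C^n\to M$
which is a submersion at some point.
\begin{enumerate}[\rm(a)]
\item \cite{KO75} If $M$ is of general type, then it is a point.
\item \cite[\S\S5, 7, 8]{Cam04} If $M$ is K\"ahler, then its Albanese map is a
fibration, and every representation $\pi_1(M)\to GL_r(\C)$ has virtually abelian
image.
\end{enumerate}
\end{theorem}

For the last assertion see also \cite{CCE15}. The next statement is the K\"ahler
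version of theorems of Cao--P\u aun and Kawamata.

\begin{theorem}[{\cite[Thms.~A and C]{Wan21}}]\label{thm:wang}
Let $M$ be a compact K\"ahler manifold. If $F$ is a very general fibre of a
fibration from $M$ to a torus, then $\kappa(M)\ge\kappa(F)$. If $\kappa(M)=0$,
then the Albanese map of $M$ is a fibration.
\end{theorem}

\begin{proposition}\label{prop:reduction}
If the general fibre of the Albanese map $\alpha:X\to A$ is of general type,
then a finite \'etale cover of $X$ is a torus.
\end{proposition}

\begin{proof}
The two theorems give $\kappa(X)\ge0$. Let $g:\hat X\to Y$ be the Iitaka
fibration, defined on a K\"ahler modification of $X$, and let $G$ be a very
general fibre. Then $\kappa(G)=0$.

\emph{Step 1. $G$ is bimeromorphic to a torus.}
Some relative pluricanonical map of $\alpha$ is an immersion on a dense Zariski
open set. Let $G'$ be a component of a very general fibre of either
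$G\to\Alb(G)$ or $G\to\alpha(G)$. It meets this open set, is contracted by
$\alpha$, and has $K_{G'}=K_{\hat X}|_{G'}$. So it is of general type. For the
first map, Theorem~\ref{thm:wang} gives $\dim G'=0$ and shows that
$G\to\Alb(G)$ is bimeromorphic. For the second map, $G'$ is then bimeromorphic
to a torus, so it is again a point. Hence $\Alb(G)$ is a finite \'etale cover of
a translate of a subtorus $A_0\subset A$. The Lie algebra $V$ of $A_0$ is the
image of $H_1(G,\R)$ in $H_1(A,\R)$, so $A_0$ does not depend on $G$.

\emph{Step 2. A torus isogenous to $A_0$ acts on $X$.}
The image $W\subset Y\times A$ of $(g,\alpha)$ has dimension $n$. It is
invariant under $A_0$, because its very general fibres $W_y$ are $A_0$-orbits.
In the Stein factorisation $\hat X\to W'\to W$, the space $W'$ is normal and
bimeromorphic to $X$. Let $R\subset W$ be the union of the singular locus and
the branch locus. The singular locus is $A_0$-invariant, and by Step 1 all
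points of a very general $W_y$ have the same number of preimages in $W'$. Such a
$W_y$ is not contained in $R$, so it is disjoint from $R$.

Thus $W'\to W$ is an unramified covering over a dense Zariski open subset of
$Y$, and there the action of the simply connected group $V$ lifts. As $W'$ is
normal and finite over $W$, the lifted action extends to $W'$ by Riemann's
extension theorem. The lattice of $A_0$ acts through the finite group
$\operatorname{Aut}(W'/W)$. So the action factors through a torus $T$ isogenous
to $A_0$, and we get a meromorphic action $T\times X\dashrightarrow X$.

This action is holomorphic. Indeed the complement of the indeterminacy locus in
a small ball is simply connected, so there the map lifts to $\C^n$, and the lift
extends by Hartogs' theorem.

\emph{Step 3. Conclusion.}
The map $\alpha$ is equivariant for $T\to A$. Choose an isogeny $A_1\to A$ such
that $T\to A$ lifts to an embedding in $A_1$. Then $T$ acts freely on the finite
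\'etale cover $X_1=X\times_AA_1$, and $K_{X_1}$ is the pull-back of the
canonical bundle of $M=X_1/T$. Therefore
$\kappa(M)=\kappa(X)=n-\dim T=\dim M$. By Theorem~\ref{thm:special}(a), $M$ is a
point, so $X_1\simeq T$.
\end{proof}

\section{Bergman kernels on the universal cover}

\subsection{Mass and non-vanishing}

A \emph{weight} is a smooth real function $w$ on $\C^n$ such that $dd^cw$ is
invariant. Its class is $[w]=[dd^cw]\in H^{1,1}(X,\R)$. Let $\sH(w)$ be the
Hilbert space of entire functions with $\int|f|^2e^{-w}d\lambda<\infty$, and let
$B_w(x,y)$ be its reproducing kernel. For $\gamma\in\Gamma$ with Jacobian
determinant $J_\gamma$, write $w\circ\gamma-w=2\operatorname{Re}h_\gamma$ with
$h_\gamma$ entire. Then
\begin{equation}\label{eq:unitary}
f\longmapsto(f\circ\gamma)\,J_\gamma\,e^{-h_\gamma}
\end{equation}
is a unitary operator of $\sH(w)$. Hence $\mu_w=B_w(z,z)e^{-w(z)}d\lambda(z)$
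is an invariant measure.

\begin{theorem}[Atiyah, Gromov]\label{thm:index}
If $[w]$ is a K\"ahler class, then
\[
\mu_w(X)=\int_Xe^{K+[w]}\td(X).
\]
\end{theorem}

\begin{proof}
If $dd^cw>0$, this is the $L^2$-index theorem \cite{Ati76}, in its form for
projective actions \cite[\S2.3]{Gro91}, applied to $(n,\bullet)$-forms with
values in the trivial bundle with metric $e^{-w}$. Indeed $\mu_w(X)$ is the von
Neumann dimension of $\sH(w)$, and the $L^2$ harmonic $(n,q)$-forms vanish for
$q>0$ by the Bochner--Kodaira inequality.

It remains to see that two weights $w,w'$ of the same class have the same mass.
Adding a pluriharmonic function does not change $\mu_w$, so we may assume that
$w-w'$ is invariant. Then $\sH(w)=\sH(w')$ as sets, and the measure
\[
B_w(y,x)B_{w'}(x,y)e^{-w(x)-w'(y)}d\lambda(x)d\lambda(y)
\]
descends to $(\C^n\times\C^n)/\Gamma$, where it is integrable by
Cauchy--Schwarz. Integrating first in $y$ gives $\mu_w(X)$, and integrating
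first in $x$ gives $\mu_{w'}(X)$.
\end{proof}

\begin{lemma}\label{lem:positive}
If $[w]$ is a K\"ahler class, then $B_w(x,x)>0$ for all $x$. Consequently $K$ is
nef.
\end{lemma}

\begin{proof}
Adding an invariant function, we may assume $dd^cw>0$. It suffices to find a
function $u$ which is bounded above, smooth in a punctured neighbourhood of $x$,
and satisfies
\[
dd^cu\ge-\tfrac12dd^cw,\qquad u(z)\le n\log|z-x|^2+O(1)\ \text{ near }x.
\]
Indeed, let $\chi$ be a cut-off function supported near $x$ and equal to $1$
around $x$. H\"ormander's estimate for $(n,1)$-forms \cite{Dem82} solves
$\bar\partial g=\bar\partial\chi$ with $\int|g|^2e^{-w-u}d\lambda<\infty$. Then
$g(x)=0$, and $\chi-g\in\sH(w)$ does not vanish at $x$.

For $lw$ in place of $w$, with $l$ large, a cut-off logarithmic pole will do,
for all $x$ in a relatively compact fundamental domain. So the invariant
function $b=B_{lw}(z,z)e^{-lw-\psi}$ lies between two positive constants. Let
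$b_m\le b$ be the analogous function for the subspace of $\sH(lw)$ of functions
vanishing to order at least $m$ at $x$. Then $b-b_m$ is a finite sum of terms
$|f|^2e^{-lw-\psi}$ with $f\in\sH(lw)$. Each term tends to $0$ at infinity, by
the mean value inequality applied to the translates \eqref{eq:unitary} of $f$ on
a fixed compact set. Thus $\{b_m=0\}$ is a compact analytic subset of $\C^n$,
hence finite. As $dd^c\log b_m\ge-dd^c(lw+\psi)$, the function
$u=\frac nm\log b_m$ works for large $m$.

Finally, for every $t>0$ the function $\log B_{t\varphi}(z,z)$ is now a smooth
plurisubharmonic weight of class $K+t[\omega]$. So $K$ is nef.
\end{proof}

\subsection{A counting argument}

The polynomial $P(s,t)=\int_Xe^{sK+t[\omega]}\td(X)$ has degree at most $n$, and
it is non-zero because $\int_X\omega^n>0$. Write $P(s,t)=t^jp(s)+O(t^{j+1})$
with $p\ne0$, and fix an integer $a\ge1$ with $p(a)\ne0$. For $t>0$ the weight
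\[
w_t=(a-1)\psi+t\varphi
\]
has a K\"ahler class. Let $B_t$ and $\mu_t$ be its kernel and its measure, and
put $d_t=\mu_t(X)=P(a,t)$. As $t\to0$, the ratio $P(ka,kt)/d_t$ tends to
$k^jp(ka)/p(a)$. Since $\deg p\le n-j$, there is a constant $C_0$ such that for
every integer $k\ge1$
\begin{equation}\label{eq:growth}
P(ka,kt)\le C_0k^nd_t\qquad\text{if $t$ is small enough in terms of $k$.}
\end{equation}

The plurisubharmonic functions $B_t(z,z)/d_t$, $t\le1$, are bounded in
$L^1_{\rm loc}$, hence locally uniformly bounded. By Cauchy--Schwarz and
Montel's theorem, $B_t/d_t$ converges locally uniformly, along a sequence
$t\to0$, to a positive semidefinite kernel $B_0$. \emph{From now on $t$ runs
through this sequence.} The measures $\mu_t/d_t$ have mass one on $X$, so
$B_0\ne0$. By \eqref{eq:unitary},
\begin{equation}\label{eq:invariance}
B_0(\gamma x,\gamma y)\,J_\gamma(x)^a\,\overline{J_\gamma(y)}^{\,a}=B_0(x,y).
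\end{equation}
So $Z=\{z\mid B_0(z,z)=0\}$ is an invariant proper analytic subset of $\C^n$.

Define $\delta_t(x,y)\in[0,\pi/2]$ by
\[
\cos\delta_t(x,y)=\frac{|B_t(x,y)|}{\sqrt{B_t(x,x)B_t(y,y)}},
\]
and define $\delta_0$ on $\C^n\setminus Z$ by the same formula. These are angles
between lines in a Hilbert space, so they are pseudodistances. They are
invariant, and $\delta_t\to\delta_0$ locally uniformly off $Z$. For $t>0$ the
reproducing property reads
\begin{equation}\label{eq:one}
\int_{\C^n}\cos^2\delta_t(x,z)\,d\mu_t(z)=1 .
\end{equation}
For $t\ge0$ and $x\notin Z$ consider the symmetric sets
\[
S_t(x,\varepsilon)=\{\gamma\in\Gamma\mid\delta_t(x,\gamma x)<\varepsilon\}.
\]

\begin{proposition}\label{prop:count}
Let $x\notin Z$ and $0<\varepsilon<\pi/2$. There is $C=C(x,\varepsilon)>0$ such
that for all small $t>0$
\[
C^{-1}\le d_t\,|S_t(x,\varepsilon)|\le C .
\]
\end{proposition}

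\begin{proof}
Fix $0<\rho<\varepsilon/4$ with $\varepsilon+\rho<\pi/2$. Choose a small ball
$U$ around $x$ with disjoint $\Gamma$-translates, and $c>0$, such that for small
$t$ we have $\delta_t(x,\cdot)<\rho$ on $U$ and $\mu_t(U)\ge cd_t$.

\emph{Upper bound.} If $\gamma\in S_t(x,\varepsilon)$, then
$\delta_t(x,\cdot)<\varepsilon+\rho$ on $\gamma U$. So \eqref{eq:one} gives
\[
|S_t(x,\varepsilon)|\cdot cd_t\cos^2(\varepsilon+\rho)\le1 .
\]

\emph{Lower bound.} Fix $k$ so large that
$\cos^{2k-2}(\varepsilon/4)\le c':=c/(2C_0k^n)$, and put
\[
m(y)=\int_{\C^n}\cos^{2k}\delta_t(y,z)\,d\mu_t(z).
\]
The weight $v=w_t+(k-1)\log B_t(z,z)$ has the K\"ahler class
$(ka-1)K+kt[\omega]$, so $\mu_v(X)=P(ka,kt)$. The function $f=B_t(\cdot,y)^k$
has squared norm $B_t(y,y)^km(y)$ in $\sH(v)$. Hence the inequality
$|f(y)|^2\le B_v(y,y)\|f\|^2$ says exactly that $\mu_t/m\le\mu_v$. By
\eqref{eq:growth},
\[
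\int_U\frac{d\mu_t}{m}\le C_0k^nd_t\le\frac{\mu_t(U)}{2c'} ,
\]
so some $y\in U$ has $m(y)\ge2c'$.

Let $D=\{z\mid\delta_t(y,z)<\varepsilon/4\}$. By \eqref{eq:one} we have
$m(y)\le\mu_t(D)+\cos^{2k-2}(\varepsilon/4)$, so $\mu_t(D)\ge c'$. As
$\mu_t(X)=d_t$, there is $z\in D$ whose orbit meets $D$ in at least $c'/d_t$
points. If $\gamma z\in D$, then
$\delta_t(x,\gamma x)\le\delta_t(x,\gamma z)+\delta_t(z,x)<\varepsilon$. Thus
$|S_t(x,\varepsilon)|\ge c'/d_t$.
\end{proof}

\section{A nilpotent subgroup}\label{sec:nil}

Call a subgroup $N\subset\Gamma$ \emph{thick} if, for every $x\notin Z$, the set
$S_0(x,1)$ lies in finitely many left cosets of $N$. Finite intersections of
thick subgroups are thick. So are conjugates, since
$S_0(\gamma x,1)=\gamma S_0(x,1)\gamma^{-1}$. In this section we prove

\begin{proposition}\label{prop:exact}
There are a thick subgroup $N\subset\Gamma$ and a finite-dimensional real
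representation $\tau$ of $\Gamma$ such that $\omega$ is exact on
$\C^n/(N\cap\ker\tau)$.
\end{proposition}

The subgroup comes from the following theorem, which we state in the
torsion-free case.

\begin{theorem}[{\cite[Cor.~1.7]{BGT12}}]\label{thm:bgt}
For every $C\ge1$ there is an integer $l$ with the following property. Every
finite non-empty symmetric subset $S$ of a torsion-free group with
$|S\cdot S|\le C|S|$ lies in $l$ left cosets of a nilpotent subgroup of class at
most $l$.
\end{theorem}

\begin{lemma}\label{lem:thick}
The group $\Gamma$ has a thick nilpotent subgroup.
\end{lemma}

\begin{proof}
Fix $x_0\notin Z$. The square of $S_t(x_0,\frac12)$ lies in $S_t(x_0,1)$. By
Proposition~\ref{prop:count} and Theorem~\ref{thm:bgt}, for small $t>0$ the set
$S_t(x_0,\frac12)$ lies in $l$ left cosets of a nilpotent group $N_t$ of class
at most $l$, with $l$ independent of $t$. Since $\Gamma$ is countable, a
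subsequence of the indicator functions of the $N_t$ converges pointwise. The
limit defines a subgroup $N$, again nilpotent of class at most $l$. Any $l+1$
elements of $S_0(x_0,\frac12)$ belong to $S_t(x_0,\frac12)$ for small $t$, so two
of them lie in the same left coset of $N$. Hence $S_0(x_0,\frac12)$ lies in $l$
left cosets of $N$.

Next, for any $x\notin Z$, finitely many left translates of $S_0(x,\frac12)$
cover $S_0(x,1)$. Indeed, suppose that $\gamma_1,\dots,\gamma_r\in S_0(x,1)$
satisfy $\delta_0(\gamma_ix,\gamma_jx)\ge\frac12$ for $i\ne j$. For small $t$
the sets $\gamma_iS_t(x,\frac15)$ are disjoint and contained in
$S_t(x,\frac65)$. So Proposition~\ref{prop:count} bounds $r$, and a maximal
family gives the cover.

If $\delta_0(x,y)<\frac14$, then $S_0(y,\frac12)\subset S_0(x,1)$. By the
preceding paragraph, the condition that $S_0(x,1)$ lies in finitely many left
cosets of $N$ is therefore locally constant in $x$. It holds at $x_0$, and
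$\C^n\setminus Z$ is connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
We use the Malcev correspondence \cite{Mal49}. A torsion-free nilpotent group
$N$ embeds functorially in the group of a nilpotent Lie algebra $\fn$ over $\Q$,
in such a way that every element has a positive power in $N$. If $N$ is finitely
generated, $\dim\fn$ is its cohomological dimension. So $\dim\fn\le2n$ for every
nilpotent $N\subset\Gamma$. Choose a thick nilpotent $N$ with $\dim\fn$ minimal.
The intersection of $N$ with finitely many of its conjugates is thick, so it has
the same Lie algebra $\fn$.

Let $\hat\Gamma$ be the group of diffeomorphisms
$(z,s)\mapsto(\gamma z,s+c(z))$ of $\C^n\times\R$, with $\gamma\in\Gamma$, which
preserve the $1$-form $\beta=ds+d^c\varphi$. Since
$\gamma^*d^c\varphi-d^c\varphi$ is closed, hence exact, we have a central
extension
\[
0\to\R\to\hat\Gamma\to\Gamma\to1 .
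\]
The preimage $\hat N$ of $N$ is torsion-free and nilpotent, and its rational Lie
algebra $\hat\fn$ is an extension of $\fn$ by $\R$. Conjugation by a lift of
$\gamma$ maps the preimage of $N\cap\gamma^{-1}N\gamma$ onto that of
$N\cap\gamma N\gamma^{-1}$, and both have Lie algebra $\hat\fn$. This defines an
action of $\Gamma$ on $\hat\fn$ which fixes $\R$ pointwise.

Let $\tau$ be the dual action on the space of $\Q$-linear maps $\hat\fn\to\R$
whose restriction to $\R$ is $\R$-linear. This real vector space has dimension
$1+\dim\fn$ and separates the points of $\hat\fn$. So $N_1=N\cap\ker\tau$ acts
trivially on $\hat\fn$, and its preimage in $\hat N$ is abelian. As $\R$ is
divisible, the extension splits over $N_1$. We obtain a principal $\R$-bundle
$(\C^n\times\R)/N_1\to\C^n/N_1$. It has a smooth section, and the pull-back of
$\beta$ by this section is a primitive of $\omega$.
\end{proof}

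\section{General type via Stokes' theorem}

\begin{proposition}\label{prop:generaltype}
Suppose that no finite \'etale cover of $X$ has larger irregularity than $X$.
Then the general fibre of the Albanese map $\alpha:X\to A$ is of general type.
\end{proposition}

\begin{proof}
\emph{Step 1. A subgroup over which $\omega$ is exact.}
Take $N$ and $\tau$ from Proposition~\ref{prop:exact}, and put
\[
\Gamma_0=\ker(\Gamma\to\pi_1(A)),\qquad L=N\cap\Gamma_0\cap\ker\tau .
\]
Then $\omega$ is exact on $\C^n/L$. By Theorem~\ref{thm:special}(b),
$\tau(\Gamma')$ is abelian for some subgroup $\Gamma'$ of finite index. The
hypothesis gives $H_1(\Gamma',\Q)\simeq H_1(\Gamma,\Q)$, so
$\Gamma_0\cap\Gamma'$ has finite image in $H_1(\Gamma',\Z)$. Hence
$\tau(\Gamma_0)$ is finite. Since $N$ is thick and $S_0(x,1)$ is symmetric, it
follows that for every $x\notin Z$
\begin{equation}\label{eq:cosets}
S_0(x,1)\cap\Gamma_0\ \text{ lies in finitely many cosets }L\gamma .
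\end{equation}

\emph{Step 2. A semipositive form.}
Write $B_0(x,y)=\sum_if_i(x)\overline{f_i(y)}$, where $(f_i)$ is an orthonormal
basis of the Hilbert space of entire functions with reproducing kernel $B_0$. By
\eqref{eq:invariance} this space is stable under
$f\mapsto(f\circ\gamma)J_\gamma^a$. So the coherent ideal it generates, whose
zero set is $Z$, descends to $X$. Let $\sigma:X'\to X$ be a principalisation of
this ideal, with divisor $E$, and put $\tilde X'=X'\times_X\C^n$. Dividing the
$f_i$ by local equations of $E$, we get a holomorphic map
\[
\Phi=[f_1:f_2:\cdots]:\tilde X'\longrightarrow\mathbb P(\ell^2).
\]
The angle between $\Phi(x)$ and $\Phi(y)$ extends $\delta_0$ to an invariant,
locally Lipschitz pseudodistance on $\tilde X'$. By \eqref{eq:invariance}, the
pull-back $\eta$ of the Fubini--Study form descends to a smooth semipositive
form on $X'$ representing $c_1(a\sigma^*K_X-E)$.

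Let $F$ be a general fibre of $\alpha\circ\sigma$, let $d=\dim F$, and let $r$
be the maximal rank of $\eta|_F$. If $r=d$, then $(a\sigma^*K_X-E)|_F$ is
semipositive, and positive at some point. By the Siu--Demailly criterion
\cite{Dem85} it is big. Adding an effective divisor we obtain $aK_F$, so $F$ is
of general type. It remains to exclude $r<d$.

\emph{Step 3. A cut-off function with compact support.}
Choose $o\in\tilde X'$ above a point of $F\setminus E$ where $\eta|_F$ has rank
$r$. We also view $o$ as a point of $\C^n\setminus Z$. Lift $\alpha\circ\sigma$
to a map from $\tilde X'$ to the universal cover of $A$, and let $\tilde F$ be
the fibre through $o$. Then $\tilde F/\Gamma_0=F$. On the manifold $\tilde F/L$
consider the locally Lipschitz function
\[
u(y)=\inf_{\gamma\in L}\delta_0(\gamma y,o).
\]
We claim that $\{u\le\frac14\}$ is compact. A sequence in this set has
representatives $y_i\in\tilde F$ with $\delta_0(y_i,o)<\frac13$. As $F$ is
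compact, after passing to a subsequence we can write $y_i=\gamma_iz_i$ with
$\gamma_i\in\Gamma_0$, where $z_i$ converges and $\delta_0(z_i,z_1)<\frac13$.
Then
\[
\delta_0(\gamma_i\gamma_1^{-1}o,o)\le
\delta_0(\gamma_1^{-1}o,z_1)+\delta_0(z_1,z_i)+\delta_0(z_i,\gamma_i^{-1}o)<1 .
\]
By \eqref{eq:cosets}, infinitely many $\gamma_i$ lie in a single coset
$L\gamma$. The corresponding $y_i$ converge in $\tilde F/L$, which proves the
claim.

\emph{Step 4. Stokes' theorem.}
The function $\chi=\max(\frac14-u,0)$ is Lipschitz with compact support, and
$\chi(o)>0$. On $\tilde F$ we have $|\chi(y)-\chi(y')|\le\delta_0(y,y')$. So,
wherever $d\chi$ exists, it vanishes on the kernel of $d(\Phi|_{\tilde F})$. At
such a point $d\chi$ and $\eta$ both come from the quotient of the tangent space
by this kernel, which has real dimension at most $2r$. Therefore
$d\chi\wedge\eta^r=0$ almost everywhere.

By Step 1 we can write $\sigma^*\omega=d\theta$ on $\tilde F/L$. If $r<d$, then
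\[
0<\int_{\tilde F/L}\chi\,\eta^r\wedge(\sigma^*\omega)^{d-r}
=-\int_{\tilde F/L}d\chi\wedge\eta^r\wedge\theta\wedge(\sigma^*\omega)^{d-r-1}=0,
\]
where the inequality holds because the integrand is non-negative, and positive
at $o$. This contradiction shows that $r=d$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hpr}]
By Theorem~\ref{thm:special}(b), every finite \'etale cover of $X$ has
irregularity at most $n$. Replace $X$ by a cover of maximal irregularity, and
apply Propositions~\ref{prop:generaltype} and~\ref{prop:reduction}. This proves
$I_n$. The case $n=4$ contains Theorem~\ref{thm:hpr}.
\end{proof}

\end{document}
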